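\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\sH}{\mathscr H}
\newcommand{\sR}{\mathscr R}
\newcommand{\hP}{\widehat{\mathscr M}}
\newcommand{\ff}{\mathsf f}
\newcommand{\fg}{\mathsf g}
\newcommand{\fv}{\mathsf v}
\newcommand{\la}{\langle}
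\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{\mathbf{Var}}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Temperature chaos in every dimension]
{Temperature chaos for the Gaussian multiplicative chaos in the Wiener space
and for directed polymers in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 60K37, 60H15, 82B44, 82D60}
\keywords{Gaussian multiplicative chaos, directed polymers, glassy phase,
temperature chaos, overlap, superconcentration}

\begin{abstract}
At low temperature, a Brownian path under the renormalized Gaussian
multiplicative chaos (GMC) on the Wiener space localizes in regions selected
by the noise. We show that these regions depend chaotically on the
temperature: in every dimension and for every pair of distinct temperatures,
two paths sampled in the same noise spend a vanishing fraction of their time
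within bounded distance of each other. This is the \emph{temperature chaos}
predicted for directed polymers by Fisher and Huse in 1991. For the lattice
polymer we also show, in every dimension, that chaos occurs beyond the scale
they predicted. If the free energy of a polymer of length $n$ has standard
deviation $\sigma_n$, then raising the inverse temperature by much more than
$\sigma_n/\sqrt n$ makes the overlap vanish. Moreover, the energy and the
entropy of a polymer with positive self-overlap have variances of order at
least $n$. The proofs use no integrability. They rest on integration by parts
along vector fields that preserve the free energy at one of the two
temperatures.
\end{abstract}

\maketitle

\section{Introduction and the main results.}

\subsection{Motivation}

A centered Gaussian field $\sH$ on a measure space $(\Omega,\mu)$ produces a
whole family of Gaussian multiplicative chaos measures
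\[
\exp\big\{\beta\sH-\tfrac12\beta^2\,\E[\sH^2]\big\}\,\d\mu,\qquad\beta>0 .
\]
For large $\beta$ these measures typically enter a \emph{glassy phase}, where
a few small regions carry the mass. All of them are built from the same field,
so one can ask whether they select the same regions. For log-correlated fields
in finite dimensions they do. There the atoms of the supercritical GMC sit at
the extremes of the field, whatever the temperature (\cite{MRV16}). For the
planar discrete Gaussian free field, two points sampled at two different low
temperatures are close with a probability that does not vanish (\cite{PZ21}).

This article answers the question on the Wiener space. Fix $d\ge1$ and let
$\bP_0$, with expectation $\bE_0$, be the law of a Brownian motion $W$ in
$\R^d$ started at $0$. Let $\dot B$ be a space-time white noise. We write
$\P$, $\E$ and $\Var$ for probability, expectation and variance over the
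noise. Let $\phi\ge0$ be smooth, radial, supported in the ball $B_{1/2}(0)$
and of integral one, and put $V=\phi\star\phi$. Define
\[
\sH_T(W)=\int_0^T\!\!\int_{\R^d}\phi(W_t-y)\,\dot B(t,y)\,\d y\,\d t,
\qquad Z_{\beta,T}=\bE_0\big[\e^{\beta\sH_T}\big].
\]
The \emph{renormalized GMC} of \cite{MSZ16}, also called the Brownian directed
polymer, is
\[
\hP_{\beta,T}(\d W)=Z_{\beta,T}^{-1}\,\e^{\beta\sH_T(W)}\,\bP_0(\d W).
\]
Its low temperature phase is the set of $\beta$ for which
\[
\Lambda(\beta)=\tfrac12\beta^2V(0)-\lim_{T\to\infty}T^{-1}\,\E\log Z_{\beta,T}
\]
is positive. Br\"oker and Mukherjee \cite{BM19} proved that in this phase the
endpoint distribution is asymptotically purely atomic, using the
compactification of \cite{MV16} and following the lattice work \cite{BC20a}.
For related models, the path itself is known to overlap with a bounded number
of favorite paths (\cite{CC13,BC20b}). These results treat one temperature at
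a time, and they suggest a close analogy with finite dimensional freezing.

Fisher and Huse \cite{FH91} predicted that a polymer behaves very differently
when the temperature is varied; see also \cite{SY02,dSB04}, and \cite{BrM87}
for spin glasses. In their picture, competing corridors of length $T$ have
free energies that differ by $T^\chi$ with $\chi<1/2$, but entropies that
differ by $T^{1/2}$. A change of temperature much larger than $T^{\chi-1/2}$
should then move the polymer to another corridor. This phenomenon is called
\emph{temperature chaos}. We prove that it occurs in every dimension.

\subsection{The results}

For $r>0$, the mean overlap of two paths sampled independently in the
\emph{same} noise, at inverse temperatures $\beta$ and $\beta'$, is
\[
\sR_{T,r}(\beta,\beta')=\frac1T\int_0^T
\E\Big[\big(\hP_{\beta,T}\otimes\hP_{\beta',T}\big)
\big(|W_t-W'_t|\le r\big)\Big]\,\d t .
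\]
In the glassy phase this quantity does not vanish on the diagonal. Indeed,
Gaussian integration by parts and the bound $V\le V(0)\1_{B_1(0)}$ give
$\partial_\beta\E\log Z_{\beta,T}\ge\beta V(0)T(1-\sR_{T,1}(\beta,\beta))$,
so that
\[
\liminf_{T\to\infty}\int_0^\beta u\,\sR_{T,1}(u,u)\,\d u\ge\Lambda(\beta)/V(0).
\]
Our first result says that it vanishes everywhere off the diagonal.

\begin{theorem}[Temperature chaos for the GMC]\label{thm:gmc}
Let $d\ge1$ and $0<\beta'<\beta<\infty$. Then for every $r>0$,
\[
\lim_{T\to\infty}\sR_{T,r}(\beta,\beta')=0 .
\]
\end{theorem}

In the terminology of \cite{MV16,BM19}, the time-$t$ marginals of
$\hP_{\beta,T}$ and $\hP_{\beta',T}$ are \emph{widely separated} for most
$t\le T$.

The theorem transfers to the mollified stochastic heat equation
$\partial_tu=\frac12\Delta u+\beta\eps^{(d-2)/2}u\,(\phi_\eps\star\dot B)$,
where $\phi_\eps=\eps^{-d}\phi(\cdot/\eps)$. Up to a time reversal of the
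noise, its normalized Feynman--Kac measure at time one is the probability
measure $\bar{\mathscr M}_{\beta,\eps}$ whose $\bP_0$-density is proportional
to
$\exp\{\beta\eps^{(d-2)/2}\int_0^1\!\int\phi_\eps(W_t-y)\dot B(t,y)\,\d y\,\d t\}$.

\begin{cor}[Temperature chaos for the stochastic heat equation]\label{cor:she}
Let $d\ge1$, $0<\beta'<\beta$ and $r>0$. As $\eps\to0$,
\[
\int_0^1\big(\bar{\mathscr M}_{\beta,\eps}\otimes
\bar{\mathscr M}_{\beta',\eps}\big)\big(|W_t-W_t'|\le r\eps\big)\,\d t\to0
\qquad\text{in }L^1(\P).
\]
\end{cor}

On the lattice we reach the scale predicted in \cite{FH91}, and the disorder
need not be Gaussian. Let $(\omega(t,x))_{t\ge1,\,x\in\Z^d}$ be i.i.d., and
assume that
\begin{equation}\label{eq:ass}
\begin{gathered}
\E\,\e^{a|\omega(1,0)|}<\infty\ \text{ for some }a>0,\text{ and}\\
\text{on some open interval $I$ the law of $\omega(1,0)$ has a smooth positive
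density }\e^{-U}.
\end{gathered}
\end{equation}
Let $\Omega_n$ be either the set of all nearest-neighbor paths
$X=(X_0,\dots,X_n)$ with $X_0=0$ (\emph{free} endpoint) or, for even $n$, the
set of those with $X_n=0$ (\emph{pinned} endpoint). Put
\[
H_n(X)=\sum_{t=1}^n\omega(t,X_t),\qquad
F_n(\beta)=\log\sum_{X\in\Omega_n}\e^{\beta H_n(X)},\qquad
\mu_{\beta,n}(X)=\e^{\beta H_n(X)-F_n(\beta)},
\]
\[
\sR_n(\beta,\beta')=\frac1n\sum_{t=1}^n
\E\big[(\mu_{\beta,n}\otimes\mu_{\beta',n})(X_t=X_t')\big].
\]

\begin{theorem}[The Fisher--Huse scale]\label{thm:lattice}
Let $d\ge1$ and assume \eqref{eq:ass}. For all $b,\eta>0$ there are $c>0$ and
$n_0$ such that the following holds. If $n\ge n_0$, $0<\beta'<\beta\le b$ and
$\sR_n(\beta,\beta')\ge\eta$, then
\begin{equation}\label{eq:FH}
\Var\big(F_n(\beta')-\lambda F_n(\beta)\big)
\ge c\,\beta'^2(\beta-\beta')^2\,n\qquad\text{for every }\lambda\in\R .
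\end{equation}
In particular, fix $\beta'>0$ and put $\sigma_n^2=\Var F_n(\beta')$. Then for
every bounded sequence $\beta_n>\beta'$,
\begin{equation}\label{eq:threshold}
\frac{(\beta_n-\beta')\sqrt n}{\sigma_n}\to\infty
\qquad\text{implies}\qquad\sR_n(\beta_n,\beta')\to0 .
\end{equation}
\end{theorem}

In the language of exponents, \eqref{eq:threshold} says that the chaos
exponent is at least $\frac12-\chi$. It does not require $\chi$ to be known,
or even to exist. Known variance bounds now give explicit statements. Part (c)
below confirms the mechanism proposed by Fisher and Huse: energy and entropy
have large fluctuations, which cancel in the free energy.

\begin{cor}\label{cor:lattice}
Assume \eqref{eq:ass}, and let $(\beta_n)$ be bounded.
\begin{itemize}
\item[(a)] Let $d\ge1$ and let the endpoint be free. Let the disorder be
Gaussian or, more generally, nearly gamma in the sense of \cite{AZ13} with
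$\E\,\e^{4\beta'|\omega(1,0)|}<\infty$. Then $\sR_n(\beta,\beta')\to0$ for
all fixed $\beta>\beta'>0$. Moreover, $\sR_n(\beta_n,\beta')\to0$ whenever
$(\beta_n-\beta')\sqrt{\log n}\to\infty$.
\item[(b)] Let $d=1$, let the endpoint be pinned, and let $\e^{-\omega(1,0)}$
be gamma distributed. Then $\sR_n(\beta_n,1)\to0$ whenever
$(\beta_n-1)n^{1/6}\to\infty$.
\item[(c)] Let $d\ge1$, $\beta>0$ and $\liminf_n\sR_n(\beta,\beta)>0$. Then
for some $c>0$ and all large $n$, the mean energy $F_n'(\beta)$ and the
entropy $F_n(\beta)-\beta F_n'(\beta)$ both have variance at least $cn$. The
hypothesis holds for standard Gaussian disorder when $\beta^2>2\log(2d)$.
\end{itemize}
\end{cor}

\begin{remark}
We do not prove the converse of \eqref{eq:threshold}, namely stability when
$\beta_n-\beta'\ll\sigma_n/\sqrt n$. Also, the overlap is an average along
the path, so the theorems make no claim about one prescribed time such as
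$t=T$.
\end{remark}

\subsection{Outline of the proof and comparison of proof techniques}

\subsubsection{Outline of the proof}
Write $F$ and $F'$ for the logarithms of the partition functions at $\beta$
and $\beta'$. We show that a positive overlap forces $\Var F'$ to be large.
For a vector field $h$ on the space of noises, with divergence $\delta(h)$,
\[
\big(\E[h\cdot\nabla F']\big)^2\le\Var(F')\;\E[\delta(h)^2].
\]
We need a field $h$, concentrated along the polymer, for which both
$\E[\delta(h)^2]$ and $|\E[h\cdot\nabla F']|$ are of order $T$.

\smallskip\noindent\emph{Step 1:} The position of the polymer is very
sensitive to the noise, so a field that follows it can have a very large
divergence. We take $h=A\nabla F$, with $A$ local and \emph{antisymmetric}.
The only nonlocal term in $\E[\delta(h)^2]$ is then $\tr((A\nabla^2F)^2)$.
This term is nonpositive because $F$ is convex in the noise.

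\smallskip\noindent\emph{Step 2:} We let $A$ rotate a rapidly oscillating mode
of the noise against a slowly varying one. The Gibbs averages of the
oscillating mode are negligible, but those of its square are not. As a result
$\E[h\cdot\nabla F']$ is, up to small errors, a multiple of $(\beta-\beta')T$
times the overlap. Since $\Var F'=o(T)$, Theorem \ref{thm:gmc} follows.

\smallskip\noindent\emph{Step 3:} On the lattice we raise the weight at one
site and lower it at a nearby site, keeping $F$ constant. An exact identity,
\eqref{eq:vD}, replaces the approximations of Step 2 and gives the right
dependence on $\beta-\beta'$. The divergence is controlled by antisymmetry
together with the Markov property of the polymer. Finally we show that at most
times the polymer has a local detour of comparable weight. This last property
has no counterpart on a tree.

\subsubsection{Comparison with earlier approaches}
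Chatterjee \cite{C14} showed that a sublinear variance is equivalent to
\emph{disorder} chaos, in which independent noise is added to the environment.
The critical scale of disorder chaos in Brownian last passage percolation was
found in \cite{GH20}. A change of temperature adds no randomness, so the
semigroup identities behind these results do not apply. Our proof takes from
\cite{C14} the principle that a small variance should cause chaos, and
supplies a mechanism for a deterministic perturbation.

Temperature chaos is known in several mean-field spin glasses
(\cite{Ch14,P16,AL26}), through the Parisi theory and the Ghirlanda--Guerra
identities. For polymers, the closest work is that of Ganguly, Ginsburg and
Himwich \cite{GGH26}. They consider the exactly solvable continuum polymer in
$d=1$, and prove that the free energies at $\beta_1$ and $\beta_2$ become
independent when $\beta_1\to\infty$ and $\beta_2/\beta_1\to\infty$. Their
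conclusion concerns free energies and does not follow from ours. Our results
concern the paths. They hold for arbitrarily close temperatures, in all
dimensions, and for models with no known exact solution or scaling limit. We
know of no earlier proof of temperature chaos for such a polymer.

Three ingredients are borrowed. The formula for $\E[\delta(h)^2]$ is classical
(see \cite{N06} for the Gaussian case). Lemma \ref{lem:markov} is a
time-inhomogeneous version of the $H_{-1}$ bound of Kipnis and Varadhan
\cite{KV86}. The sublinear variance bounds go back to \cite{BKS03}. They are
due to Alexander and Zygouras \cite{AZ13} on the lattice, and to Gu and
Komorowski \cite{GK22} for the Brownian polymer.

\smallskip\noindent\emph{Organization of the rest of the article:}
Section \ref{sec:fields} carries out Step 1, and Section \ref{sec:gmc} proves
Theorem \ref{thm:gmc}. Section \ref{sec:lattice} proves Theorem
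\ref{thm:lattice} up to the existence of detours. That fact and the two
corollaries are proved in Section \ref{sec:final}. Appendix \ref{sec:app}
contains a proof of the variance bound for the GMC.

Throughout, $\la\cdot\ra$ and $\cov$ denote mean and covariance under the
polymer measure at $\beta$, and $\la\cdot\ra'$ and $\cov'$ those at $\beta'$.
Constants $C$ may change from line to line and never depend on $T$ or $n$.

\section{Vector fields that preserve the free energy.}\label{sec:fields}

\subsection{Two variance inequalities}

For a vector field $h=(h_p)$ we write $Dh=(\partial_qh_p)_{p,q}$.

\begin{lemma}\label{lem:div}
Let $(\omega_p)$ be finitely many i.i.d.\ variables whose law has a smooth
positive density $\e^{-U}$ on an open interval $I$, and let $h$ be a smooth
vector field. Assume one of the following.
\begin{itemize}
\item[(i)] The law is standard Gaussian, $I=\R$, and $h$ and its derivatives
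grow at most polynomially.
\item[(ii)] The field $h$ and its derivatives are bounded, and each $h_p$
vanishes unless $\omega_p$ lies in a fixed compact subset of $I$.
\end{itemize}
Then for every smooth, square integrable $G$ with bounded gradient,
\[
\big(\E[h\cdot\nabla G]\big)^2\le
\Var(G)\;\E\Big[\sum_pU''(\omega_p)h_p^2+\tr\big((Dh)^2\big)\Big].
\]
\end{lemma}

\begin{proof}
Put $\delta(h)=\sum_p(U'(\omega_p)h_p-\partial_ph_p)$. Integration by parts
gives $\E[h\cdot\nabla G]=\E[G\,\delta(h)]$, and in particular
$\E\,\delta(h)=0$. By the Cauchy--Schwarz inequality it remains to compute
$\E[\delta(h)^2]$. We have
$\partial_q\delta(h)=U''(\omega_q)h_q+\delta(\partial_qh)$, so two more
integrations by parts give
\[
\E[\delta(h)^2]=\E[h\cdot\nabla\delta(h)]
=\sum_q\E\big[U''(\omega_q)h_q^2+\partial_qh\cdot\nabla h_q\big].\qedhere
\]
\end{proof}

The next lemma is the central point of the proof of Theorem \ref{thm:gmc}. Its
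right-hand side involves only the diagonal blocks of the Hessian of $F$.

\begin{lemma}\label{lem:convex}
Let $x_1,y_1,\dots,x_N,y_N$ be independent standard Gaussians. Let $F$ and $G$
be smooth functions of them, with bounded derivatives of all positive orders,
and let $F$ be convex. Write $\nabla_i=(\partial_{x_i},\partial_{y_i})$ and
$\{G,F\}_i=\partial_{x_i}G\,\partial_{y_i}F-\partial_{y_i}G\,\partial_{x_i}F$.
Then
\[
\Big(\sum_i\E\big[x_i\{G,F\}_i\big]\Big)^2\le\Var(G)\sum_i
\E\Big[(1+x_i^2)|\nabla_iF|^2+2|x_i|\,|\nabla_iF|\,\|\nabla_i^2F\|\Big].
\]
\end{lemma}

\begin{proof}
Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, let $A$ be
block diagonal with blocks $x_iJ$, and put $h=A\nabla F$. Then
$h\cdot\nabla G=\sum_ix_i\{G,F\}_i$ and $|h|^2=\sum_ix_i^2|\nabla_iF|^2$.
Moreover $Dh=A\nabla^2F+B$, where $B$ is block diagonal and its $i$-th block
has columns $J\nabla_iF$ and $0$.

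By convexity, $\nabla^2F=S^2$ for a real symmetric matrix $S$. The matrix
$SAS$ is antisymmetric, so
\[
\tr\big((A\nabla^2F)^2\big)=\tr\big((SAS)^2\big)\le0 .
\]
Since $A$ and $B$ are block diagonal,
\[
|\tr(A\,\nabla^2F\,B)|\le\sum_i|x_i|\,|\nabla_iF|\,\|\nabla_i^2F\|,
\qquad\tr(B^2)\le\sum_i|\nabla_iF|^2 .
\]
The claim now follows from Lemma \ref{lem:div}, with $U''=1$.
\end{proof}

\subsection{Application to the GMC}

Fix $f,g\in C_c^\infty(\R^d)$ and $\tau\in(0,1]$, and let $T\ge1$. The index
$j$ runs over $1,\dots,\lfloor T/\tau\rfloor$, and $I_j=((j-1)\tau,j\tau]$.
For $i=(j,z)$ with $z\in\R^d$, define the path functionals
\[
\ff_i(W)=\frac1\tau\int_{I_j}(\phi\star f)(W_t-z)\,\d t,\qquad
\fg_i(W)=\frac1\tau\int_{I_j}(\phi\star g)(W_t-z)\,\d t,
\]
and the random variable
\begin{equation}\label{eq:Gamma}
\Gamma_i=\beta'\cov'(\ff_i,\ff_i)\la\fg_i\ra-\beta\la\fg_i\ra'\cov(\ff_i,\ff_i)
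+\beta\la\ff_i\ra'\cov(\ff_i,\fg_i)-\beta'\cov'(\ff_i,\fg_i)\la\ff_i\ra .
\end{equation}

\begin{prop}\label{prop:bracket}
There is a constant $C=C(f,g,\tau,\phi,\beta,\beta')$ such that for all
$T\ge1$,
\[
\Big|\sum_j\int_{\R^d}\E[\Gamma_{j,z}]\,\d z\Big|
\le C\sqrt{T\,\Var(\log Z_{\beta',T})} .
\]
\end{prop}

\begin{proof}
The variable $\Gamma_i$ is quadratic in $f$, linear in $g$, and zero when
$g=f$. By Gram--Schmidt we may therefore assume that $f\perp g$ in
$L^2(\R^d)$ and $\|f\|_2^2=\|g\|_2^2=\tau$. Choose $L$ such that $f$ and $g$
are supported in $B_{L-1}(0)$. Fix $z_0\in\R^d$ and a finite set of indices
$i=(j,z)$ with $z\in z_0+3L\Z^d$. The variables
\[
x_i=\dot B\big(\tau^{-1}\1_{I_j}\otimes f(\cdot-z)\big),\qquad
y_i=\dot B\big(\tau^{-1}\1_{I_j}\otimes g(\cdot-z)\big)
\]
are independent standard Gaussians, and their covariances with $\sH_T(W)$ are
$\ff_i(W)$ and $\fg_i(W)$. Hence
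\[
\sH_T=\sH^\perp+\sum_i(x_i\ff_i+y_i\fg_i),
\]
where the field $\sH^\perp$ is independent of $(x_i,y_i)_i$.

Condition on $\sH^\perp$. Since $\ff_i$ and $\fg_i$ are bounded,
$F=\log Z_{\beta,T}$ and $G=\log Z_{\beta',T}$ are smooth convex functions of
$(x_i,y_i)_i$ with bounded derivatives. We have
\[
\{G,F\}_i=\beta\beta'\big(\la\ff_i\ra'\la\fg_i\ra-\la\fg_i\ra'\la\ff_i\ra\big),
\qquad\partial_{x_i}\{G,F\}_i=\beta\beta'\,\Gamma_i ,
\]
so that $\E[x_i\{G,F\}_i\,|\,\sH^\perp]=\beta\beta'\,\E[\Gamma_i\,|\,\sH^\perp]$.

Put $m_i=\la\tau^{-1}\int_{I_j}\1\{|W_t-z|\le L\}\,\d t\ra$. Then
$0\le m_i\le1$ and $\sum_im_i\le T/\tau$. Both $|\ff_i|$ and $|\fg_i|$ are at
most a constant times the functional averaged in $m_i$. Therefore
$|\nabla_iF|$, $\|\nabla_i^2F\|$, $|\Gamma_i|$ and $|\partial_{x_i}^2m_i|$ are
all at most $Cm_i$. Integrating by parts twice,
\[
\E[x_i^2m_i\,|\,\sH^\perp]=\E[m_i+\partial_{x_i}^2m_i\,|\,\sH^\perp]
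\le C\,\E[m_i\,|\,\sH^\perp].
\]
Lemma \ref{lem:convex} thus gives
$|\sum_i\E[\Gamma_i|\sH^\perp]|\le C(T\Var(G|\sH^\perp))^{1/2}$. Averaging
over $\sH^\perp$, we obtain $|\sum_i\E\,\Gamma_i|\le C(T\Var G)^{1/2}$.

The constant does not depend on the finite index set, and
$|\Gamma_i|\le Cm_i$ is summable. So the bound extends to the sum over all $j$
and all $z\in z_0+3L\Z^d$. Integrating over $z_0\in[0,3L)^d$ finishes the
proof.
\end{proof}

\section{Temperature chaos in the Wiener space.}\label{sec:gmc}

\subsection{Regularity on small scales}

To evaluate \eqref{eq:Gamma} we need two facts, uniformly in $T$: the path
moves little in a short time, and its marginals are smooth on small scales.
Put $o_j(W)=1\wedge\sup_{s,t\in I_j}|W_s-W_t|$.

\begin{lemma}\label{lem:reg}
There is $C=C(d,\phi,\beta)$ such that for $T\ge1$, $\tau\in(0,1]$ and
$k\in\R^d$,
\[
\frac\tau T\sum_j\E\la o_j\ra\le C\sqrt\tau,\qquad
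\frac1T\int_0^T\E\big|\la\e^{\mathrm ik\cdot W_t}\ra\big|^2\,\d t
\le C\big(1\wedge|k|^{-1}\big).
\]
\end{lemma}

\begin{proof}
Let $\Phi$ be a bounded function of two paths. We have
$\E\,\e^{\beta\sH_T(W)+\beta\sH_T(W')}\le\e^{2\beta^2V(0)T}$, and
$\E\log Z_{\beta,T}\ge0$ by Jensen's inequality. Two more applications of
Jensen's inequality give
\begin{equation}\label{eq:annealed}
\E\la\Phi\ra^{\otimes2}\le\E\log\la\e^\Phi\ra^{\otimes2}
\le\log\bE_0^{\otimes2}[\e^\Phi]+2\beta^2V(0)T .
\end{equation}
Take first $\Phi=\tau^{-1/2}\sum_jo_j(W)$. By independence of increments and
Brownian scaling, $\log\bE_0[\e^\Phi]\le CT/\tau$. This proves the first
bound.

For the second we may assume $|k|\ge1$. Put $Y_t=k\cdot(W_t-W_t')$ and
$\Phi=|k|\int_0^T\cos Y_t\,\d t$, so that
$\la\Phi\ra^{\otimes2}=|k|\int_0^T|\la\e^{\mathrm ik\cdot W_t}\ra|^2\,\d t$.
Under $\bP_0^{\otimes2}$, It\^o's formula gives
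\[
\cos Y_T-1=M_T-|k|^2\int_0^T\cos Y_t\,\d t,
\]
where $M$ is a martingale with quadratic variation at most $2|k|^2T$. Hence
$\Phi\le2+M_T/|k|$ and $\log\bE_0^{\otimes2}[\e^\Phi]\le2+T$. Now apply
\eqref{eq:annealed}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gmc}}

\noindent{\bf Step 1: The two modes.}
Let $g\in C_c^\infty(\R^d)$ be even, with $0\le g\le1$ and $g=1$ on
$B_{r+2}(0)$. For $m\in\N$ put
\[
f=\frac{\partial_1^{2m}\phi}{\|\partial_1^{2m}V\|_2},\qquad
P=\phi\star f,\qquad Q=\phi\star g,\qquad K=P^2\star Q .
\]
The function $P$ is even, is supported in $B_1(0)$, and has $\|P\|_2=1$. The
function $Q$ is even, takes values in $[0,1]$, and equals one on $B_{r+1}(0)$.
So $K$ is even and $K(x)\ge\1\{|x|\le r\}$.

Let $\nu_m(\d k)=(2\pi)^{-d}|\widehat P(k)|^2\,\d k$. This is the probability
measure with density proportional to $k_1^{4m}|\widehat V(k)|^2$. Since
$\widehat V$ is analytic and not identically zero,
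$\int_{|k_1|\ge2u}|\widehat V|^2>0$ for every $u>0$. Hence
$\nu_m(|k|\le u)\le C_u2^{-4m}$, and
\begin{equation}\label{eq:kappa}
\kappa_m:=\int\big(1\wedge|k|^{-1}\big)\,\nu_m(\d k)\to0
\qquad\text{as }m\to\infty .
\end{equation}
Below, $C_m$ may depend on $m$ but not on $\tau$, and $C$ depends on neither.

\smallskip\noindent{\bf Step 2: The error terms.}
For every path, $\int\ff_{j,z}^2\,\d z\le\|P\|_2^2=1$. Put
$a_j=(\int\la\ff_{j,z}\ra^2\,\d z)^{1/2}\le1$, and define $a_j'$ in the same
way from $\la\cdot\ra'$. Since $0\le\fg_i\le1$, we have
$|\cov(\ff_i,\fg_i)|\le\la\ff_i^2\ra^{1/2}$, and likewise at $\beta'$. By
\eqref{eq:Gamma} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:err}
\int\Big|\Gamma_{j,z}-\beta'\la\ff_{j,z}^2\ra'\la\fg_{j,z}\ra
+\beta\la\fg_{j,z}\ra'\la\ff_{j,z}^2\ra\Big|\,\d z\le2\beta(a_j+a_j').
\end{equation}
By Jensen's inequality and Plancherel's theorem,
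\[
a_j^2\le\frac1\tau\int_{I_j}\int
\big|\la\e^{\mathrm ik\cdot W_t}\ra\big|^2\,\nu_m(\d k)\,\d t .
\]
Lemma \ref{lem:reg}, applied at both temperatures, therefore gives
\begin{equation}\label{eq:aj}
\frac\tau T\sum_j\E[a_j+a_j']\le C\sqrt{\kappa_m}.
\end{equation}

\smallskip\noindent{\bf Step 3: The main terms.}
For $t\in I_j$, with norms taken in the variable $z$,
\[
\|\ff_{j,z}(W)-P(W_t-z)\|_2\le C_m\,o_j(W),\qquad
\|\fg_{j,z}(W)-Q(W_t-z)\|_\infty\le C\,o_j(W).
\]
Consequently, for any two paths,
\[
\Big|\int\ff_{j,z}(W)^2\,\fg_{j,z}(W')\,\d z
-\frac1\tau\int_{I_j}K(W_t-W_t')\,\d t\Big|
\le C_m\big(o_j(W)+o_j(W')\big).
\]
Because $K$ is even, the second integral is symmetric in $W$ and $W'$. So the
two products in \eqref{eq:err} are approximated by the \emph{same} quantity,
but they carry the different coefficients $\beta'$ and $\beta$. It follows
that
\begin{multline*}
\frac{\beta-\beta'}\tau\int_{I_j}
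\big(\hP_{\beta,T}\otimes\hP_{\beta',T}\big)\big[K(W_t-W_t')\big]\,\d t\\
\le-\int\Gamma_{j,z}\,\d z+2\beta(a_j+a_j')+C_m\big(\la o_j\ra+\la o_j\ra'\big).
\end{multline*}
Take expectations, sum over $j$ and multiply by $\tau/T$. The intervals $I_j$
cover $[0,T]$ up to a set of length at most one. By Proposition
\ref{prop:bracket}, \eqref{eq:aj} and Lemma \ref{lem:reg},
\[
(\beta-\beta')\Big(\sR_{T,r}(\beta,\beta')-\frac1T\Big)
\le C_{m,\tau}\sqrt{\frac{\Var(\log Z_{\beta',T})}T}
+C\sqrt{\kappa_m}+C_m\sqrt\tau .
\]
By Theorem \ref{thm:var}, the first term on the right tends to zero as
$T\to\infty$. We then let $\tau\to0$, and finally $m\to\infty$ using
\eqref{eq:kappa}.\qed

\section{The Fisher--Huse scale on the lattice.}\label{sec:lattice}

\subsection{Forks and the proof of Theorem \ref{thm:lattice}}

In this section and in Section \ref{sec:detour}, constants $C$ depend only on
$d$, $b$ and the law of the disorder. For a site $p=(t,x)$ write
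$\1_p(X)=\1\{X_t=x\}$, $\rho_p=\la\1_p\ra$ and $\rho_p'=\la\1_p\ra'$.

A \emph{fork} is a quadruple $e=(t,w,x,y)$ with $x\ne y$, such that each of
the steps $w\to x$ and $w\to y$ is the $t$-th step of some path in $\Omega_n$.
When a fork is given, the letters $w,x,y$ also stand for the sites $(t-1,w)$,
$(t,x)$, $(t,y)$. The probabilities of its two branches are
\[
\pi_x=\la\1_w\1_x\ra>0,\qquad\pi_y=\la\1_w\1_y\ra>0 .
\]
Each site belongs to a bounded number of forks, so
\begin{equation}\label{eq:count}
\sum_e\pi_x\pi_y\le\sum_e\rho_w\le Cn .
\end{equation}
Fix a nonzero function $\psi\in C_c^\infty(I)$ with $\psi\ge0$. The theorem
follows from two propositions.

\begin{prop}\label{prop:fork}
For $0<\beta'<\beta\le b$ and $\lambda\in\R$,
\[
\beta'(\beta-\beta')\sum_e
\E\big[\psi(\omega_x)\psi(\omega_y)\,\pi_x\pi_y\,\rho_y^2\,\rho_x'\big]
\le C\sqrt{n\,\Var\big(F_n(\beta')-\lambda F_n(\beta)\big)} .
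\]
\end{prop}

Let $\Q$ be the joint law of the disorder, a path $X$ sampled from
$\mu_{\beta,n}$, and an independent uniform time $t\in\{1,\dots,n\}$.

\begin{prop}[Detours]\label{prop:detour}
For every $\eps>0$ there are $M,\kappa>0$ and $n_0$ such that the following
holds for $n\ge n_0$ and $0<\beta\le b$. With $\Q$-probability at least
$1-\eps$, there is a fork $(t,w,x,y)$ with $w=X_{t-1}$ and $x=X_t$ such that
\[
|\omega_x|\le M,\qquad|\omega_y|\le M,\qquad\pi_y\ge\kappa\rho_x .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:lattice}, assuming Propositions
\ref{prop:fork} and \ref{prop:detour}]
Under $\Q$, write $x$ for the site $(t,X_t)$. The variable $\rho_x'\in[0,1]$
has mean $\sR_n(\beta,\beta')\ge\eta$, so $\Q(\rho_x'\ge\eta/2)\ge\eta/2$. At
each time at most $2/\eta$ sites have $\rho'\ge\eta/2$. Hence
\[
\Q\big(\rho_x'\ge\eta/2,\ \rho_x<\eta^2/16\big)\le\eta/8 .
\]
Apply Proposition \ref{prop:detour} with $\eps=\eta/8$. With probability at
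least $\eta/4$ there is then a fork as in that proposition with
$\rho_x'\ge\eta/2$ and $\rho_y\ge\pi_y\ge\kappa\eta^2/16$. Put
$\Theta_e=\pi_x\pi_y\rho_y^2\rho_x'$. Since $\pi_x$ is the probability that
$X$ takes the step $w\to x$, we get
\begin{equation}\label{eq:lower}
\frac1n\sum_e\E\big[\Theta_e\,\1\{|\omega_x|\vee|\omega_y|\le M\}\big]
\ge\frac\eta4\Big(\frac{\kappa\eta^2}{16}\Big)^3\frac\eta2 .
\end{equation}
Enlarge $M$ so that $\psi$ is supported in $[-M,M]$. The partial derivatives
of $\log\Theta_e$ are bounded by $5b$. So $\Theta_e$ changes by a factor of at
most $\e^{20bM}$ as $(\omega_x,\omega_y)$ varies in $[-M,M]^2$. Integrating
over these two variables first,
\[
\E[\psi(\omega_x)\psi(\omega_y)\Theta_e]\ge
\e^{-20bM}\big(\E\,\psi(\omega_x)\big)^2\,
\E\big[\Theta_e\,\1\{|\omega_x|\vee|\omega_y|\le M\}\big].
\]
Together with \eqref{eq:lower} and Proposition \ref{prop:fork}, this proves
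\eqref{eq:FH}. The choice $\lambda=0$ gives \eqref{eq:threshold}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fork}}

To a fork $e$ we attach a vector field on the space of environments and a
function of the path,
\[
v_e=\rho_y\,\partial_{\omega_x}-\rho_x\,\partial_{\omega_y},\qquad
\fv_e=\rho_y\1_x-\rho_x\1_y .
\]
Note that $\la\fv_e\ra=0$. The following estimate holds for each fixed
environment.

\begin{lemma}\label{lem:markov}
For all real numbers $(\alpha_e)$,
\[
\Big\la\Big(\sum_e\alpha_e\fv_e\Big)^2\Big\ra
\le8\sum_e\alpha_e^2\,\frac{\rho_w}{\pi_x\pi_y}.
\]
\end{lemma}

\begin{proof}
Group the forks by their time, to write
$S=\sum_e\alpha_e\fv_e=\sum_tg_t(X_t)$. Put
$u_t(x)=\la\sum_{s\ge t}g_s(X_s)\,|\,X_t=x\ra$. The path is a Markov chain
under $\mu_{\beta,n}$. So the martingale $\la S\,|\,X_0,\dots,X_t\ra$, which
starts at zero, has increments $u_t(X_t)-\la u_t(X_t)\,|\,X_{t-1}\ra$. Hence
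\[
\la S^2\ra=\frac12\sum_e\frac{\pi_x\pi_y}{\rho_w}\big(u_t(x)-u_t(y)\big)^2 .
\]
Expanding the square instead gives
\[
\la S^2\ra=\sum_t\big\la2g_t(X_t)u_t(X_t)-g_t(X_t)^2\big\ra
\le2\sum_e\alpha_e\rho_x\rho_y\big(u_t(x)-u_t(y)\big).
\]
By the Cauchy--Schwarz inequality and the first formula, the last expression
is at most
$2\big(\sum_e\alpha_e^2\rho_w/(\pi_x\pi_y)\big)^{1/2}(2\la S^2\ra)^{1/2}$.
\end{proof}

\noindent{\bf Step 1: An exact identity.}
Fix a fork $e$ and put
\[
D_e=\rho_y\rho_x'-\rho_x\rho_y',\qquad O_e=\rho_y^2\rho_x'+\rho_x^2\rho_y' .
\]
Then $v_eF_n(\beta)=0$ and $v_eF_n(\beta')=\beta'D_e$. Differentiating Gibbs
averages, we find
\begin{gather*}
v_e\rho_x=-v_e\rho_y=\beta\rho_x\rho_y,\qquad
v_e\pi_x=\beta\rho_y\pi_x,\qquad v_e\pi_y=-\beta\rho_x\pi_y,\\
v_e\rho_x'=\beta'\rho_x'(\rho_y-D_e),\qquad
v_e\rho_y'=-\beta'\rho_y'(\rho_x+D_e).
\end{gather*}
Thus $v_eD_e=-\beta\rho_x\rho_y(\rho_x'+\rho_y')+\beta'O_e-\beta'D_e^2$. Since
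$\rho_x\rho_y(\rho_x'+\rho_y')=O_e-(\rho_y-\rho_x)D_e$, this gives
\begin{equation}\label{eq:vD}
v_e(\pi_x\pi_yD_e)=\pi_x\pi_y
\Big[2\beta(\rho_y-\rho_x)D_e-(\beta-\beta')O_e-\beta'D_e^2\Big].
\end{equation}
The last two terms have the same sign because $\beta'<\beta$.

The field $v_e$ has zero Euclidean divergence, as
$\partial_{\omega_x}\rho_y=\partial_{\omega_y}\rho_x$. Multiply \eqref{eq:vD}
by $\psi(\omega_x)\psi(\omega_y)$, take expectations, and integrate by parts
on the left. We obtain
\begin{equation}\label{eq:identity}
\E\Big[\psi(\omega_x)\psi(\omega_y)\pi_x\pi_y
\big((\beta-\beta')O_e+\beta'D_e^2\big)\Big]=\E[c_eD_e],
\end{equation}
where, with $\psi_*=\psi'-U'\psi+2\beta\psi$,
\[
c_e=\pi_x\pi_y(\theta_1\rho_y-\theta_2\rho_x),\qquad
\theta_1=\psi_*(\omega_x)\psi(\omega_y),\qquad
\theta_2=\psi(\omega_x)\psi_*(\omega_y).
\]
Let $h=\sum_ec_ev_e$ and $G=F_n(\beta')-\lambda F_n(\beta)$. Then
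$h\cdot\nabla G=\beta'\sum_ec_eD_e$. By \eqref{eq:identity}, the left-hand
side in Proposition \ref{prop:fork} is at most $\E[h\cdot\nabla G]$.

The field $h$ satisfies condition (ii) of Lemma \ref{lem:div}, and
$\sum_p|U''(\omega_p)|h_p^2\le Cn$ by \eqref{eq:count}. It therefore remains
to show that
\begin{equation}\label{eq:trace}
\tr\big((Dh)^2\big)\le Cn .
\end{equation}

\smallskip\noindent{\bf Step 2: The trace.}
The field $h$ depends on $\omega$ through the factors $\theta_1,\theta_2$ and
through Gibbs averages at $\beta$. Split $Dh=B+\beta\Sigma$ accordingly. The
matrix $B$ contains the derivatives of $\theta_1$ and $\theta_2$. Its entries
are bounded, and $\sum_{p,q}|B_{pq}|\le Cn$ by \eqref{eq:count}.

By the chain rule, $\Sigma_{pq}=\cov(N_p,\1_q)$, with the path functions
\begin{align*}
N_p&=\sum_e\Big[\1\{p=x\}\big(\rho_y\alpha_e+c_e\1_y\big)
-\1\{p=y\}\big(\rho_x\alpha_e+c_e\1_x\big)\Big],\\
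\alpha_e&=(\theta_1\rho_y-\theta_2\rho_x)\,\1_w\,(\pi_y\1_x+\pi_x\1_y)
+\pi_x\pi_y(\theta_1\1_y-\theta_2\1_x).
\end{align*}
The entries of $\Sigma$ are bounded, so
$\tr((Dh)^2)\le\beta^2\tr(\Sigma^2)+Cn$. Note also that
\begin{equation}\label{eq:alpha}
\la\alpha_e^2\ra\le C\pi_x\pi_y .
\end{equation}

Consider the kernel $\mathsf K(X,Y)=\sum_p\1_p(X)N_p(Y)$ in
$L^2(\mu_{\beta,n}^{\otimes2})$. It equals $\mathsf K_1+\mathsf K_2$, where
\[
\mathsf K_1(X,Y)=\sum_e\fv_e(X)\alpha_e(Y),\qquad
\mathsf K_2(X,Y)=\sum_ec_e\big(\1_x(X)\1_y(Y)-\1_y(X)\1_x(Y)\big).
\]
Let a bar denote centering in each of the two variables. This is an orthogonal
projection, and it commutes with the exchange of $X$ and $Y$. Let the
superscripts s and a denote the symmetric and antisymmetric parts of a kernel.
Since $\mathsf K_2$ is antisymmetric,
\[
\tr(\Sigma^2)=\big\la\bar{\mathsf K}(X,Y)\,\bar{\mathsf K}(Y,X)\big\ra^{\otimes2}
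=\|\bar{\mathsf K}^{\rm s}\|^2-\|\bar{\mathsf K}^{\rm a}\|^2
\le\|\bar{\mathsf K}_1^{\rm s}\|^2\le\|\mathsf K_1\|^2 .
\]
Apply Lemma \ref{lem:markov} for each fixed $Y$, and then \eqref{eq:alpha} and
\eqref{eq:count}:
\[
\|\mathsf K_1\|^2\le8\sum_e\la\alpha_e^2\ra\frac{\rho_w}{\pi_x\pi_y}
\le C\sum_e\rho_w\le Cn .
\]
This proves \eqref{eq:trace} and the proposition.\qed

\section{Final details.}\label{sec:final}

\subsection{Proof of Proposition \ref{prop:detour}}\label{sec:detour}

A detour is obtained by exchanging two different steps of the path. So we
first show that long straight stretches are rare. We may assume that the
disorder is centered.

\smallskip\noindent{\bf Step 1: Straight stretches.}
Let $\ell$ be large, $n\ge2\ell$ and $k=2\lfloor n/(2\ell)\rfloor$. Divide the
steps into $k$ blocks of length $\ell$ and a remainder of length less than
$2\ell$. Call a block \emph{straight} if all its steps are equal. The number
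$\mathcal N$ of straight blocks is a function of the skeleton
$\mathbf s=(X_\ell,X_{2\ell},\dots,X_{k\ell},X_n)$. The set $\mathcal S$ of
skeletons satisfies $\log|\mathcal S|\le Cn\ell^{-1}\log\ell$. Let
$F(\mathbf s)$ be the logarithm of the sum of $\e^{\beta H_n}$ over the paths
with skeleton $\mathbf s$. It is a sum of point-to-point free energies.

Let $A$ be the largest expected point-to-point free energy of length $\ell$.
By Jensen's inequality, $A\ge\ell\log(2d)-d\log(2\ell+1)\ge\ell/2$. A straight
block consists of one path, so its expected free energy is zero. That of the
remainder lies in $[0,C\ell]$, by Jensen's inequality and \eqref{eq:ass}.
Hence
\[
\E F(\mathbf s)\le\big(k-\mathcal N(\mathbf s)\big)A+C\ell .
\]
A skeleton that alternates between a maximizing endpoint and the origin shows
that $\E F_n(\beta)\ge kA$. Since
\[
A\la\mathcal N\ra\le\log\la\e^{A\mathcal N}\ra
=\log\sum_{\mathbf s}\e^{F(\mathbf s)+A\mathcal N(\mathbf s)}-F_n(\beta),
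\]
we conclude that
\begin{equation}\label{eq:straight}
A\,\E\la\mathcal N\ra\le C\ell+\log|\mathcal S|
+\E\max_{\mathbf s}\big(F(\mathbf s)-\E F(\mathbf s)\big).
\end{equation}

For fixed $\mathbf s$, at most $(4\ell+1)^d$ sites can be visited at time $t$.
Let $Y_t$ be the maximum of $|\omega|$ over these sites. By \eqref{eq:ass},
$\E\,\e^{cY_t/\log\ell}\le C$ for some $c>0$. Reveal the disorder one time
layer after another. The martingale increments of $F(\mathbf s)$ are then
bounded by $b(Y_t+\E Y_t)$. So for $\ell$ large and $u=\ell^{-1/2}$,
\[
\E\,\e^{u(F(\mathbf s)-\E F(\mathbf s))}\le\exp\{Cnu^2\log^2\ell\}.
\]
The last term in \eqref{eq:straight} is therefore at most
$u^{-1}\log|\mathcal S|+Cnu\log^2\ell$, and we obtain
\[
\frac\ell n\,\E\la\mathcal N\ra\le C\Big(\frac{\log^2\ell}{\sqrt\ell}+\frac\ell n\Big).
\]
Put $L=2\ell$. If $t\le n-2L$ and the steps $t,\dots,t+L$ are all equal, then
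the first block starting at or after step $t$ is straight. Each block arises
in this way from at most $\ell$ values of $t$. We can thus fix $\ell$ so that
for all large $n$, with $\Q$-probability at least $1-\eps/3$,
\begin{equation}\label{eq:E1}
t+L\le n,\quad\text{and one of the steps $t+1,\dots,t+L$ differs from step $t$.}
\end{equation}

\smallskip\noindent{\bf Step 2: Large weights.}
Call a time $s$ \emph{bad} for $X$ if $|\omega(s,z)|>M$ for some $z$ with
$|z-X_s|_1\le2$. Given $q\in(0,1)$, choose $M$ so that for a fixed path each
time is bad with probability at most $q$. These events are independent. So the
number $\mathcal B(X)$ of bad times satisfies $\E\,q^{-\mathcal B(X)}\le2^n$.
Summing over at most $(2d)^n$ paths and using Jensen's inequality,
\[
\E\max_X\mathcal B(X)\le\frac{n\log(4d)}{\log(1/q)} .
\]
If $q$ is small enough, then with $\Q$-probability at least $1-\eps/3$,
\begin{equation}\label{eq:E2}
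\text{no time in $[t,(t+L)\wedge n]$ is bad for $X$.}
\end{equation}

\smallskip\noindent{\bf Step 3: The exchange.}
Given $t$ and $X_t=x$, the segment $(X_{t-1},\dots,X_{(t+L)\wedge n})$ takes
at most $(2d)^{L+1}$ values. Put $\kappa_0=\frac\eps3(2d)^{-L-1}$. With
$\Q$-probability at least $1-\eps/3$,
\begin{equation}\label{eq:E3}
\text{the segment followed by $X$ has $\mu_{\beta,n}$-probability at least }
\kappa_0\rho_x .
\end{equation}
Suppose that \eqref{eq:E1}, \eqref{eq:E2} and \eqref{eq:E3} hold. Exchange
step $t$ with a different step among $t+1,\dots,t+L$. The new segment has the
same endpoints and passes through some $y\ne x$ at time $t$. It differs from
the old one at no more than $L$ times, and by $\ell^1$-distance at most two.
So $|\omega_x|,|\omega_y|\le M$, and the new segment has probability at least
$\e^{-2bML}\kappa_0\rho_x$. This is a lower bound for $\pi_y$.\qed

\subsection{Proofs of the corollaries}

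\begin{proof}[Proof of Corollary \ref{cor:she}]
Rescale time by $\eps^{-2}$ and space by $\eps^{-1}$. By the scaling of
Brownian motion and of white noise, the pair
$(\bar{\mathscr M}_{\beta,\eps},\bar{\mathscr M}_{\beta',\eps})$ becomes, in
law, $(\hP_{\beta,T},\hP_{\beta',T})$ with $T=\eps^{-2}$. The mean of the
integral is therefore $\sR_{T,r}(\beta,\beta')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lattice}]
Under the assumptions of (a), \cite[Theorem 1.1]{AZ13} states that
\[
\P\big(|F_n(\beta')-\E F_n(\beta')|>u\sqrt{n/\log n}\,\big)\le C\e^{-cu}
\qquad\text{for all }u>0 .
\]
Hence $\sigma_n^2\le Cn/\log n$. The model in (b), at $\beta'=1$, is the
log-gamma polymer of \cite{S12}. For this model $\sigma_n^2\le Cn^{2/3}$ by
\cite[Theorem 3.21]{BSS24}. Both claims now follow from \eqref{eq:threshold}.

For (c), take $0<\eta<\liminf_n\sR_n(\beta,\beta)$ and fix a large $n$. By
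continuity, \eqref{eq:FH} applies to all $\beta'<\beta$ close enough to
$\beta$. Use it with $1+\lambda(\beta'-\beta)$ in place of $\lambda$, divide
by $(\beta-\beta')^2$, and let $\beta'\uparrow\beta$. The difference quotients
of $F_n$ are dominated by $\max_X|H_n(X)|\in L^2$, so
\[
\Var\big(F_n'(\beta)-\lambda F_n(\beta)\big)\ge c\beta^2n
\qquad\text{for all }\lambda\in\R .
\]
Now take $\lambda=0$ and $\lambda=1/\beta$. For standard Gaussian disorder,
integration by parts gives
\[
\beta n\big(1-\sR_n(\beta,\beta)\big)=\E F_n'(\beta)
\le\E\max_XH_n(X)\le n\sqrt{2\log(2d)},
\]
which proves the last assertion.
\end{proof}

\appendix
\section{Sublinear variance.}\label{sec:app}

The following bound is due to Gu and Komorowski \cite{GK22}. We include a
short proof, by the hypercontractive method of \cite{BKS03,C14}, so that the
proof of Theorem \ref{thm:gmc} is self-contained.

\begin{theorem}\label{thm:var}
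For $d\ge1$ and $\beta>0$ there is $C$ such that
$\Var(\log Z_{\beta,T})\le CT/\log T$ for all $T\ge2$.
\end{theorem}

\begin{proof}
The Malliavin derivative of $F=\log Z_{\beta,T}$ is $\beta q$, where
$q(t,y)=\la\phi(W_t-y)\ra\le\|\phi\|_\infty$. The Poincar\'e inequality gives
$\Var F\le\beta^2V(0)T$, so we may assume that $T$ is large. Let $(P_s)$ be
the Ornstein--Uhlenbeck semigroup and put $\bar q=\E q$. By
hypercontractivity,
\[
\E[q\,P_sq]=\|P_{s/2}q\|_2^2\le\|q\|_{1+\e^{-s}}^2\le C\bar q^{\,1+\tanh(s/2)} .
\]
The semigroup formula for the variance then gives
\begin{equation}\label{eq:hyper}
\Var F=\beta^2\!\int_0^\infty\!\e^{-s}\!\iint\E[q\,P_sq]\,\d y\,\d t\,\d s
\le C\!\int_0^\infty\!\e^{-s}\!\iint\bar q^{\,1+\tanh(s/2)}\,\d y\,\d t\,\d s .
\end{equation}
We bound $\bar q$ using the invariance of the law of the noise under the
shears $(u,y)\mapsto(u,y+(u\wedge t)v)$, $v\in\R^d$.

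By this invariance and the Cameron--Martin formula,
$\log\la\e^{v\cdot W_t}\ra=\frac12|v|^2t+F^v-F$, where $F^v$ has the same law
as $F$. Hence
\[
\E\la|v\cdot W_t|\ra\le\log2+\tfrac12|v|^2T+4\sqrt{\Var F}.
\]
Taking $|v|=T^{-1/4}$ along each axis gives $\E\la|W_t|\ra\le CT^{3/4}$. By
Markov's inequality,
\begin{equation}\label{eq:far}
\int_{|y|>T^{4/5}}\bar q(t,y)\,\d y\le CT^{-1/20}.
\end{equation}

Under $\hP_{\beta,T}$ the density of $W_t$ is $p_tY/\int p_tY$, where $p_t$ is
the heat kernel and $Y(x)=\bE_0[\e^{\beta\sH_T}\,|\,W_t=x]$. By shear
invariance the field $Y$ is stationary. So $\E[Y(x)/\int_{B_R(x)}Y]$ does not
depend on $x$, and averaging over $x\in B_{R/2}(0)$ shows that it is at most
$|B_{R/2}(0)|^{-1}$. Take $R=T^{1/10}$. If $t\ge T^{9/10}$ and
$|x|\le2T^{4/5}$, then $p_t(x)\le C\inf_{B_R(x)}p_t$. Therefore
\begin{equation}\label{eq:near}
\bar q(t,y)\le CT^{-1/10}\qquad\text{for }t\ge T^{9/10},\ |y|\le T^{4/5}.
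\end{equation}
The function $\bar q$ is bounded and $\int\bar q(t,y)\,\d y=1$. So
\eqref{eq:far} and \eqref{eq:near} give
$\iint\bar q^{\,1+\theta}\le CT^{1-\theta/20}$ for all $\theta\in[0,1]$.
Inserting this into \eqref{eq:hyper} proves the theorem.
\end{proof}

\end{document}
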